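# Finite determination of the dimensions of affine Deligne–Lusztig varieties, and the Görtz–Haines–Kottwitz–Reuman conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each quasi-split reductive group, we prove that the nonemptiness and the dimension of all affine Deligne–Lusztig varieties $X_w(b)$ in the affine flag variety are governed by one finite, computable table. There is no regularity hypothesis on $w$ or $b$. As a consequence, we prove the conjecture of Görtz, Haines, Kottwitz and Reuman that compares an arbitrary $b$ with the basic class for all sufficiently long $w$, including those in the critical strips.

## 1. Introduction

Let $G$ be a quasi-split connected reductive group over a non-archimedean local field, with Frobenius $\sigma$ and Iwahori–Weyl group $\widetilde W$. Nonemptiness and dimension questions for general groups reduce to this case [GHN, §2]. We set $\dim\emptyset=-\infty$.

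Let $\Phi$ be the reduced root system of the affine Weyl group $W_a=Q^\vee\rtimes W$, with simple roots $\Delta$. The base alcove $\mathfrak a$ lies in the dominant chamber, and $t^\lambda\in\widetilde W$ acts by translation by $\lambda$. Write
$$w=w_1t^\lambda w_2,$$
where $w_1,w_2\in W$, $\lambda$ is dominant, and $t^\lambda w_2$ is minimal in $Wt^\lambda w_2$. He's virtual dimension is
$$d_w(b)=\tfrac12\bigl(\ell(w)+\ell(\sigma^{-1}(w_2)w_1)-\operatorname{def}(b)\bigr)-\langle\rho,\nu_b\rangle .$$
For a $\sigma$-orbit $o\subset\Delta$, let $\varpi_o$ be the sum of the corresponding fundamental weights, and put
$$n_o(w,b)=\lceil\langle\varpi_o,\lambda-\nu_b\rangle\rceil .$$
By Mazur's inequality, $X_w(b)$ is empty unless $\kappa(w)=\kappa(b)$ and all $n_o\ge0$.

### Previous results

The Deligne–Lusztig reduction computes $\dim X_w(b)$ for any single pair $(w,b)$ [He14]. The main general results are the following.

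* For basic $b$, Görtz, He and Nie determined nonemptiness [GHN]. He determined the dimension when $w$ lies in a shrunken Weyl chamber [He14].
* For arbitrary $b$, He determined both when $w$ is shrunken and $\nu_b$ is sufficiently far below $\lambda$ [He21]. Translations $b$ were treated earlier in [He16, MST].
* Both are known for special families, such as cordial elements [MV] and elements with finite Coxeter part [HNY].
* Schremmer gave a formula in terms of the double Bruhat graph when $\lambda$ is very regular compared with $\lambda-\nu_b$ [Sch2]. For split $G$ and $\lambda$ of depth at least twice the Coxeter number, Sadhukhan expresses the dimension as a maximum over boundedly many cordial elements [Sad, §4].

For elements in the critical strips, that is, outside the shrunken chambers, the main general prediction is Conjecture 9.5.1(b) of [GHKR]. It compares any $b$ with the basic class for all long $w$. He's theorem [He21] covers the shrunken case of this conjecture. To our knowledge the general case has remained open.

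### Results

**Theorem A.** *There is an integer $C$, depending only on $(\Phi,\sigma)$, with the following property. For all $w$ and $b$ with $\kappa(w)=\kappa(b)$, the quantity*
$$d_w(b)-\dim X_w(b),$$
*which is $+\infty$ when $X_w(b)$ is empty, depends only on*
$$w_1,\qquad w_2,\qquad \bigl(\min(\langle\alpha,\lambda\rangle,C)\bigr)_{\alpha\in\Delta},\qquad \bigl(\min(n_o(w,b),C)\bigr)_{o}.$$
*There is an algorithm that computes such a $C$, and the resulting finite table, from $(\Phi,\sigma)$.*

**Corollary B.** *Let $\kappa(w)=\kappa(b)$, and let $[b_0]$ be the basic class with $\kappa(b_0)=\kappa(b)$.*

1. *If $n_o(w,b)\ge C$ for all $o$, then $X_w(b)\ne\emptyset$ if and only if $X_w(b_0)\neq\emptyset$, and*
$$\dim X_w(b)=\dim X_w(b_0)-\tfrac12\bigl(\langle2\rho,\nu_b\rangle+\operatorname{def}(b)-\operatorname{def}(b_0)\bigr).$$
2. *Suppose $G_{\rm ad}$ is simple over the base field. There is a constant $C'$, depending only on $G$, such that the same conclusion holds whenever $\ell(w)\ge C'(1+\langle2\rho,\nu_b\rangle)$.*

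Part 2 is Conjecture 9.5.1(b) of [GHKR], with a threshold linear in $\nu_b$. Simplicity is needed because, in a product, $w$ can be long and still trivial in one factor. Together with [GHN], part 2 determines the nonemptiness of $X_w(b)$ for each $b$ and all but finitely many $w$ in the adjoint group.

*Proof of Corollary B.* Part 1 follows from Theorem A, since $n_o(w,b_0)\ge n_o(w,b)$. In part 2, $\sigma$ is transitive on the components of $\Phi$. Positivity of the inverse Cartan matrix then gives $c>0$ with
$$\langle\varpi_o,\lambda\rangle\ge c\langle2\rho,\lambda\rangle\ge c(\ell(w)-|\Phi^+|)$$
for all $o$. Since $\langle\varpi_o,\nu_b\rangle\le\langle\rho,\nu_b\rangle$, part 1 applies. ∎

For split $G$ and $\lambda$ far from all walls, Theorem A can also be extracted from [Sad]. The new content lies near the walls, and above all in the critical strips. We do not obtain a numerical bound for $C$ or a closed formula for the entries of the table.

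### Method

We compactify the set of pairs $(w,b)$ and study a minimal point at infinity where the theorem fails. The reduction method moves this point into a normal form. We exclude the normal forms using ordinary conjugation in a loop group, where Newton strata are cut out by coefficients of characters.

The last step applies Krull's principal ideal theorem to a conical family of arcs, modelled on the Vinberg monoid. It adapts the jet-scheme proof of inversion of adjunction in [EMY]. The guiding picture is the theorem that all Steinberg fibres have the same boundary in the wonderful compactification [HT]. Neither result is used in the proof.

## 2. Notation and quoted facts

Let $V$ be the real span of the coroots, with a scalar product invariant under $W$ and $\sigma$. We replace coweights by their images in $V$. Let $v^+$ be the dominant conjugate of $v$, let $v^\diamond$ be the $\sigma$-average of $v^+$, and put
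$$\|v\|_o=\langle\varpi_o,v^+\rangle .$$
For dominant $\sigma$-invariant vectors, $\nu\le\nu'$ means $\|\nu\|_o\le\|\nu'\|_o$ for all $o$.

For a Weyl chamber $D$, transport by $W$ gives simple roots $\Delta_D$, an element $\sigma_D\in W\sigma$, and weights $\varpi^D_o$. We also regard $o$ as a subset of $\Delta_D$. On $\overline D$ we have $\|\cdot\|_o=\varpi_o^D$.

Let $\mathcal W$ be the set of affine maps $x(p)=\bar xp+x(0)$ with $\bar x\in W\sigma$ and $x(0)$ in the coweight lattice $P^\vee$. An element $w\in\widetilde W$ gives $x=w\sigma\in\mathcal W$. We use the following terms.

* The *length* $\ell(x)$ is the number of walls separating $\mathfrak a$ from $x\mathfrak a$.
* The *Newton vector* of $x$ is $\lim x^n(0)/n$. Its dominant conjugate is $\nu_x$.
* The *axis* of $x$ is the set of $p$ for which $xp-p$ is the Newton vector. We call $x$ *axial* if its axis meets $\overline{\mathfrak a}$.
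* For an alcove $A=y\mathfrak a$ with $y\in W_a$, put $x_A=y^{-1}xy$. Its length is the number of walls separating $A$ from $xA$.
* A gallery is *monotone* for $x$ if $\ell(x_A)$ never increases along it.

Crossing a wall $\Pi$ of $A$ conjugates $x_A$ by a simple reflection. It changes the set of separating walls only at $\Pi$ and $x\Pi$. In particular, the step is monotone if $\Pi$ separates $A$ from $xA$.

A *pair* is a couple $(x,\nu)$ with $x\in\mathcal W$ and $\nu=\nu_y$ for some $y\in W_ax$. If $\kappa(w)=\kappa(b)$, then $(w\sigma,\nu_b)$ is a pair [He14, Theorem 3.7]. For any dominant $\sigma$-invariant $\nu$, put
$$n_o(x,\nu)=\lceil\|x(0)\|_o-\|\nu\|_o\rceil,\qquad \mathbf n=(n_o)_o,\qquad|\mathbf n|=\sum_on_o .$$
The number $\|x(0)\|_o-n_o(x,\nu)$ depends only on $\nu$ and the coset $W_ax$.

We use the following known results.

**(F1)** [HN, §2]. From any alcove there is a monotone gallery to an alcove $A$ such that $x_A$ is axial and has minimal length in its $W_a$-conjugacy class.

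**(F2)** [GH, Corollary 2.5.3], [He14]; see also [He21]. Let $s$ be a simple affine reflection.

* If $\ell(sw\sigma(s))=\ell(w)$, then $\dim X_w(b)=\dim X_{sw\sigma(s)}(b)$.
* If $\ell(sw\sigma(s))=\ell(w)-2$, then $\dim X_w(b)=1+\max(\dim X_{sw}(b),\dim X_{sw\sigma(s)}(b))$.
* If $w$ has minimal length in its $\sigma$-conjugacy class, then $X_w(b)\ne\emptyset$ exactly when $\dot w\in[b]$. Its dimension is then $\ell(w)-\langle2\rho,\nu_b\rangle$.

**(F3)** [He14, Corollary 10.4], [He16, Theorem 2.30]. We have $\dim X_w(b)\le d_w(b)$.

**(F4)** [Ko], [Sch1, Proposition 3.9]. If $\kappa(w)=\kappa(b)$, then
$$\sum_on_o(w,b)=\langle\rho,\lambda-\nu_b\rangle+\tfrac12\operatorname{def}(b).$$

## 3. A model using ordinary conjugation

Choose $e\ge1$ with $eP^\vee\subset Q^\vee$ and $\sigma^e=1$. Let $k$ be the algebraic closure of a finite prime field of characteristic prime to $e$. Put $K=k((t))$ and $\mathcal O=k[[t]]$.

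Let $H$ be the split simply connected group with root system $\Phi$ and maximal torus $T$. Let $\sigma$ act on $H$ as a pinned automorphism, and trivially on $K$. For an affine root $\alpha+n$, put $U_{\alpha+n}=U_\alpha(kt^n)$. Let $I_A\subset H(K)$ be the Iwahori subgroup containing the $U_{\tilde\alpha}$ with $\tilde\alpha>0$ on $A$, and put $I=I_{\mathfrak a}\subset H(\mathcal O)$.

From now on $t^\beta$ denotes $(e\beta)(t^{1/e})$. Represent $x\in\mathcal W$ by $\dot x=t^{-x(0)}\dot{\bar x}$, where $\dot{\bar x}\in N_H(T)\sigma$ is defined over the prime field. Then $\dot x$ normalizes $H(K)$, and
$$\dot xU_{\tilde\alpha}\dot x^{-1}=U_{\tilde\alpha\circ x^{-1}}.$$

For $g\in H(\overline K)\sigma$, conjugate the semisimple part of $g^e$ to some $h\in T(\overline K)$, and put $\nu_g=(-\operatorname{val}(h)/e)^+$. This vector is $\sigma$-invariant, because $g^e$ commutes with $g$ and so is $H$-conjugate to $\sigma(g^e)$. We have $\nu_{\dot x}=\nu_x$.

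Let $V_o$ be the irreducible module of highest weight $\varpi_o$. Extend it to $H\rtimes\langle\sigma\rangle$ so that $\sigma$ fixes a highest weight vector, and let $\chi_o$ be its character. For $g\in\dot xH(K)$, the element $t^{\|x(0)\|_o}\chi_o(g)$ lies in $K$. For $g\in\dot xI$ it lies in $\mathcal O$.

The following is a twisted form of Kottwitz's description of Newton strata [Ko].

**Lemma 3.1.** *Let $g\in\dot xH(K)$, and let $\nu$ be dominant and $\sigma$-invariant. Then $\nu_g\le\nu$ if and only if*
$$\operatorname{val}\bigl(t^{\|x(0)\|_o}\chi_o(g)\bigr)\ge n_o(x,\nu)\quad\text{for all }o .$$

*Proof.* The condition says that $-\operatorname{val}\chi_o(g)\le\|\nu\|_o$. The eigenvalues of $g$ on $V_o$ have valuations $-\langle\mu,\nu_g\rangle$, where $\mu$ runs over the weights. This proves necessity.

Conversely, let $J\subset\Delta$ consist of the roots vanishing on $\nu_g$. If $o\not\subset J$, exactly one eigenvalue has minimal valuation, so
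$$\|\nu_g\|_o=-\operatorname{val}\chi_o(g)\le\|\nu\|_o .$$
Thus $\nu-\nu_g=\sum c_\alpha\alpha^\vee$ with $c_\alpha\ge0$ for $\alpha\notin J$. The vector
$$\sum_{\alpha\in J}c_\alpha\alpha^\vee=\nu-\nu_g-\sum_{\alpha\notin J}c_\alpha\alpha^\vee$$
is $J$-dominant, so its coefficients are nonnegative too. ∎

Applying the lemma to $g=\dot y$ with $y\in W_ax$ gives, for a pair $(x,\nu)$ and any dominant $\sigma$-invariant $\nu'$,
$$\nu\le\nu'\iff\mathbf n(x,\nu)\ge\mathbf n(x,\nu').\tag{3.1}$$
In particular, a pair is determined by $x$ and $\mathbf n$.

On $\dot xI$ we have $\nu_g\le x(0)^\diamond$, and the denominators of $\nu_g$ are bounded. So $i\mapsto\nu_{\dot xi}$ takes finitely many values. By Lemma 3.1, it factors through a finite-dimensional quotient of $I$ and has locally closed fibres.

Let $c(x,\nu)\in\mathbb N\cup\{\infty\}$ be the codimension of $\{i\in I:\nu_{\dot xi}=\nu\}$. For a finite subfield $\mathbb F_q\subset k$, let $P_x(\nu)$ be the Haar probability of this set in $I(\mathbb F_q)$. In statements about measures, we always take points over $\mathbb F_q((t))$.

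The next lemma uses the successive approximation of [GHKR, Theorem 2.1.2].

**Lemma 3.2.** *Let $A$ be an alcove and $p\in\overline A$. Let $R\supset T$ be the intersection of two parabolic subgroups whose set of roots is*
$$\{\alpha:\ \alpha(xp-p)\le0\ \text{ and }\ \alpha(x^{-1}p-p)\le0\}.$$
*Then $P_{x_A}$ is the distribution of $\nu_{\dot xr}$ for Haar-random $r\in I_A\cap R$.*

*Proof.* By conjugation, $P_{x_A}$ is the distribution of $\nu_{\dot xi}$ for $i\in I_A$. Choose a generic $p'\in A$ close to $p$. Let $(I_m)_{m>0}$ be the Moy–Prasad filtration of $I_A$ at $p'$, and put $\Gamma_m=(I_A\cap R)I_m$.

For small $m$ we have $\Gamma_m=I_A$. For large $m$, the distribution on $\Gamma_m$ equals that on $I_A\cap R$. It therefore suffices to compare $\Gamma_m$ with $\Gamma_{m+}$.

If these groups differ, then $\Gamma_m=U_{\tilde\alpha}\Gamma_{m+}=\Gamma_{m+}U_{\tilde\alpha}$, where $\tilde\alpha(p')=m$ and the linear part of $\tilde\alpha$ is not a root of $R$. Hence $\tilde\alpha(x^{-1}p')>m$ or $\tilde\alpha(xp')>m$. Let $u\in U_{\tilde\alpha}$.

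In the first case $h=\dot xu\dot x^{-1}$ lies in $I_{m+}$, and $h(\dot xi)h^{-1}=\dot x\,uih^{-1}$. In the second case $h=\dot x^{-1}u^{-1}\dot x$ lies in $I_{m+}$, and $u^{-1}(\dot xi)u=\dot x\,hiu$.

These formulas give measure-preserving bijections from $\Gamma_{m+}$ to $u\Gamma_{m+}$ and to $\Gamma_{m+}u$ respectively, and they preserve $\nu_{\dot xi}$. So all the cosets have the same distribution. ∎

**Lemma 3.3.** *Let $s$ be a simple affine reflection.*

1. *If $x$ is axial, then $P_x$ is concentrated at $\nu_x$.*
2. *If $\ell(sxs)=\ell(x)$, then $P_x=P_{sxs}$.*
3. *If $\ell(sxs)=\ell(x)-2$, then $P_x=(1-q^{-1})P_{sx}+q^{-1}P_{sxs}$.*

*Proof.* For part 1, apply Lemma 3.2 with $p\in\overline{\mathfrak a}$ on the axis. Then $R$ is the centralizer of the Newton vector. All the groups $\dot x^j(I\cap R)\dot x^{-j}$ lie in the parahoric subgroup of $R$ attached to $p$. So for $r\in I\cap R$, the elements $(\dot xr)^n\dot x^{-n}$ stay in a bounded group. Hence $\dot xr$ and $\dot x$ have the same spectral radius on every $V_o$, and $\nu_{\dot xr}=\nu_x$.

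For the other parts, let $m_y$ be the bi-invariant probability measure on $I\dot yI$. The convolutions $m_s*m_y$ and $m_y*m_s$ give the same mass to any conjugation-invariant set. The Iwahori–Matsumoto relations say that
$$m_y*m_s=\begin{cases}m_{ys}&\text{if }\ell(ys)>\ell(y),\\(1-q^{-1})m_y+q^{-1}m_{ys}&\text{if }\ell(ys)<\ell(y),\end{cases}$$
and similarly on the left. Apply this with $y=sx$ or $y=xs$, whichever is shorter than $x$. If neither is shorter and $\ell(sxs)=\ell(x)$, then $sxs=x$. ∎

By (F1) and Lemma 3.3, $P_x(\nu)$ is a polynomial in $q^{-1}$, and it vanishes unless $(x,\nu)$ is a pair. By the Lang–Weil estimates, $c(x,\nu)=-\deg_qP_x(\nu)$. Comparing Lemma 3.3 with (F2) gives, for $x=w\sigma$ and $\kappa(w)=\kappa(b)$,
$$\dim X_w(b)=\ell(x)-\langle2\rho,\nu_b\rangle-c(x,\nu_b).$$
Related comparisons appear in [MV] and [HeL].

For a pair $(x,\nu)$, define
$$\theta(x,\nu)=|\mathbf n(x,\nu)|-c(x,\nu),\qquad\delta(x,\nu)=\ell(x)-2\sum_o\|x(0)\|_o+2\theta(x,\nu).$$
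By (F4),
$$\delta(w\sigma,\nu_b)=\ell(\sigma^{-1}(w_2)w_1)-2\bigl(d_w(b)-\dim X_w(b)\bigr).\tag{3.2}$$
Lemma 3.3 gives
$$\delta(x,\nu)=\begin{cases}\delta(sxs,\nu)&\text{if }\ell(sxs)=\ell(x),\\ \max\bigl(\delta(sxs,\nu),\,1+\delta(sx,\nu)\bigr)&\text{if }\ell(sxs)=\ell(x)-2.\end{cases}\tag{3.3}$$

For axial $x$ we have $\delta(x,\nu_x)\ge\ell(x)-\langle2\rho,\nu_x\rangle\ge0$. Every $(\Phi,\sigma)$ and every pair arise from an unramified adjoint group. So (3.2), (3.3), (F1) and (F3) show that
$$\delta\in\{-\infty,0,1,\dots,|\Phi^+|\}.\tag{3.4}$$
In particular, $\theta$ is bounded above. Note also that $\delta>-\infty$ implies $\mathbf n\ge0$.

We need the following form of the Hodge–Newton reduction of [GHKR, GHN].

**Lemma 3.4.** *Let $D$ be a chamber and $J\subset\Delta_D$ a $\sigma_D$-stable subset. Let $\mathcal N$ be the set of $D$-positive roots outside $\Phi_J$. Suppose that $\bar x\in W_J\sigma_D$ and that $\alpha(x(0))\ge2$ for all $\alpha\in\mathcal N$. Let $x_J$ be the map induced by $x$ on $V/\Phi_J^\perp$.*

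1. *If $\delta(x,\nu)>-\infty$, then $n_o(x,\nu)=0$ for $o\not\subset J$.*
2. *Let $(x,\nu)$ be a pair with $\mathbf n\ge0$ and $n_o=0$ for $o\not\subset J$. Then there is a pair $(x_J,\nu_J)$ for $\Phi_J$ with the same $\delta$ and the same $n_o$ for $o\subset J$.*

*Proof.* Let $\lambda$ be the conjugate of $x(0)$ in $\overline D$. It lies in $W_Jx(0)$. Let $\lambda'$ be its $\sigma_D$-average, and let $\nu_0$ be the component of $\lambda'$ in $\Phi_J^\perp$. For an alcove $A$, write $A_J$ for the $\Phi_J$-alcove containing it. Let $W_{a,J}$ be the affine Weyl group of $\Phi_J$.

Let $y\in W_{a,J}x$ and $p\in A$. The number of walls separating $A$ from $yA$ that are not $\Phi_J$-walls is
$$\sum_{\alpha\in\mathcal N}\bigl|\lfloor\alpha(yp)\rfloor-\lfloor\alpha(p)\rfloor\bigr|\ \ge\ \sum_{\alpha\in\mathcal N}\alpha(x(0)).$$
Indeed, $\bar y$ permutes $\mathcal N$, so the right side equals the sum without absolute values. Call $(y,A)$ *tight* if equality holds. By hypothesis $(x,\mathfrak a)$ is tight.

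We claim that for tight $(y,A)$, the distribution $P_{y_A}$ is the image of $P_{(y_J)_{A_J}}$ under $\nu_J\mapsto(\nu_J+\nu_0)^+$. Induct on $\ell(y_A)$, and follow a gallery given by (F1).

* A step across a wall that is not a $\Phi_J$-wall leaves $A_J$ unchanged. By tightness it cannot lower the length. So it preserves both length and tightness.
* A step across a $\Phi_J$-wall $\Pi$ changes the two lengths equally and preserves tightness. If the lengths drop, the extra term in Lemma 3.3(3) corresponds to $(s_\Pi y,A)$, which is tight and shorter.

Both sides therefore obey the same recursion. At the end of the gallery both elements are axial, so the claim follows.

Now represent Newton points in $\overline D$. If $P_{x_J}(\nu_J)\ne0$, then $\lambda'-(\nu_J+\nu_0)$ is a nonnegative combination of coroots from $J$. Hence $\nu_J+\nu_0$ already lies in $\overline D$. This proves part 1.

In part 2, (3.1) gives $\nu\le\lambda'$. The equalities $n_o=0$ then force $\nu=\nu_J+\nu_0$ with $\nu_J$ in the span of $\Phi_J^\vee$, and $\nu$ is positive on $\mathcal N$. The claim gives $c(x,\nu)=c(x_J,\nu_J)$. By tightness, $\ell-2\sum_o\|\cdot(0)\|_o$ is the same for $x$ and $x_J$. So the values of $\delta$ agree.

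It remains to see that $(x_J,\nu_J)$ is a pair. Choose $y\in W_ax$ with Newton vector $\nu$. Since $\bar y$ fixes $\nu$, it lies in $W_J\sigma_D$. The vector $y(0)-x(0)\in Q^\vee$ is killed by $\varpi_o^D$ for $o\not\subset J$, so it lies in $\mathbb Z\Phi_J^\vee+(1-\sigma_D)Q^\vee$. After conjugating $y$ by a translation, we have $y\in W_{a,J}x$, as required. ∎

## 4. Points at infinity

Put $\overline{\mathbb Z}=\mathbb Z\cup\{\pm\infty\}$. Map pairs to the compact space $W\sigma\times\overline{\mathbb Z}^{\,\Phi}\times\overline{\mathbb Z}^{\,\Delta/\sigma}$ by
$$(x,\nu)\longmapsto\bigl(\bar x,\ (\alpha(x(0)))_{\alpha\in\Phi},\ \mathbf n(x,\nu)\bigr).$$
Let $\Omega$ be the closure of the image. A statement holds *near* $\omega\in\Omega$ if it holds for all pairs mapping to some neighbourhood of $\omega$.

**Theorem 4.1.** *The function $\delta$ is constant near every point of $\Omega$.*

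This implies the existence of $C$ in Theorem A. If no $C$ worked, then for each $C$ there would be two pairs with the same truncated data and, by (3.2), different values of $\delta$. Along a subsequence, both sequences of pairs would converge to the same point of $\Omega$.

We prove Theorem 4.1 by induction on the rank. Rank zero is trivial. The function $\delta$ is additive over $\sigma$-stable product decompositions of $\Phi$, so we assume that $\sigma$ is transitive on the components.

### The structure near a point

For $\omega\in\Omega$, let $\Phi_M$ be the set of roots whose coordinate $\omega_\alpha$ is finite. There is a facet $\mathfrak f$ of the arrangement of root hyperplanes on which $\alpha$ is positive, zero or negative according as $\omega_\alpha$ is $+\infty$, finite or $-\infty$. To see this, take a sequence of pairs $(x_j,\nu_j)$ tending to $\omega$, and consider $x_j(0)-x_{j_0}(0)$ for $j\gg j_0\gg0$.

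Near $\omega$, the element $\bar x$ is constant, and $x(0)$ is constant modulo $\Phi_M^\perp=\operatorname{span}\mathfrak f$. For $p\in\mathfrak a$, the quantity
$$\ell(x)-2\sum_o\|x(0)\|_o=\sum_{\alpha>0}\bigl(|\lfloor\alpha(xp)\rfloor|-|\alpha(x(0))|\bigr)\tag{4.1}$$
is also constant near $\omega$.

For fixed $\gamma\in V$, the difference $\|x(0)+\gamma\|_o-\|x(0)\|_o$ is constant near $\omega$. Indeed, the two vectors lie in fixed closed chambers containing $\mathfrak f$, and the weights $\varpi_o^D$ of these chambers agree on $\Phi_M^\perp$.

It follows that for fixed $y,y'\in W_a$, the pair $(yxy',\nu)$ converges as $(x,\nu)\to\omega$, and $\ell(yxy')-\ell(x)$ is constant near $\omega$. Write $\omega_A$ for the limit of $(x_A,\nu)$.

Call an alcove $A$ *accessible* if some fixed gallery from $\mathfrak a$ to $A$ is monotone for all $x$ near $\omega$. Call a step *forward* if it crosses a wall $\alpha=n$, with $\alpha(\mathfrak f)>0$, in the direction of increasing $\alpha$. A fixed forward step is monotone near $\omega$, because its wall separates the current alcove from the image of that alcove under $x$.

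In particular, $\mathfrak a+\xi$ is accessible for every $\xi\in\mathfrak f\cap Q^\vee$, and
$$x_{\mathfrak a+\xi}(p)=x(p)+\bar x\xi-\xi .\tag{4.2}$$

### A minimal counterexample

For $d\in\mathbb Z$, let $\mathcal B_d\subset\Omega$ be the set of points that are limits both of pairs with $\delta=d$ and of pairs with $\delta<d$. It is closed. By (3.4), we must show that every $\mathcal B_d$ is empty. Suppose not, and **fix the least $d$ with $\mathcal B_d\neq\emptyset$**.

**Lemma 4.2.** *Let $\omega\in\mathcal B_d$, and let $A$ be accessible. Then $\omega_A\in\mathcal B_d$. Moreover, every pair near $\omega$ with $\delta(x,\nu)=d$ satisfies*
$$P_x(\nu)=(1+O(q^{-1}))\,q^{-(\ell(x)-\ell(x_A))/2}\,P_{x_A}(\nu)\qquad(q\to\infty).$$

*Proof.* It suffices to treat one step $x\mapsto sxs$. The case of equal lengths is immediate, so suppose that the length drops.

By (3.3), pairs near $\omega$ with $\delta(x,\nu)<d$ have $\delta(sxs,\nu)<d$ and $\delta(sx,\nu)<d-1$. The limit of $(sx,\nu)$ does not lie in $\mathcal B_{d-1}$, which is empty. Hence $\delta(sx,\nu)\ne d-1$ near $\omega$.

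So pairs near $\omega$ with $\delta(x,\nu)=d$ have $\delta(sxs,\nu)=d$ and $\delta(sx,\nu)<d-1$. This proves the first assertion. It also gives $c(sx,\nu)>1+c(sxs,\nu)$, and the second assertion follows from Lemma 3.3(3). ∎

**Lemma 4.3.** *There is a point $\omega\in\mathcal B_d$ with $\bar x\Phi_M=\Phi_M$, and a rational point $p\in\overline{\mathfrak a}$, such that near $\omega$*
$$xp-p=\mu_x+\zeta .$$
*Here $\mu_x\in\mathfrak f$, and $\zeta$ is a constant rational vector in the span of $\Phi_M^\vee$ with $\bar x\zeta=\zeta$.*

*Proof.* Choose $\omega\in\mathcal B_d$ with $|\Phi_M|$ minimal, and let $\xi\in\mathfrak f\cap Q^\vee$. By Lemma 4.2, the points $\omega_{\mathfrak a+N\xi}$ lie in $\mathcal B_d$. So does any accumulation point of them as $N\to\infty$.

By (4.2), the roots with finite coordinate at such an accumulation point are those $\alpha\in\Phi_M$ with $\alpha(\bar x\xi)=0$. They form the set $\Phi_M\cap\bar x\Phi_M$. Minimality gives $\bar x\Phi_M=\Phi_M$.

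Thus $x$ induces a map $x_M$ on $V/\Phi_M^\perp$, which is constant near $\omega$. By (F1) for $\Phi_M$, there is a gallery of $\Phi_M$-alcoves that is monotone for $x_M$, starts at the one containing $\mathfrak a$, and ends at one whose closure meets the axis of $x_M$.

We lift this gallery. Suppose that $A$ is accessible and lies in the $\Phi_M$-alcove $B$. Let $B'$ be either $B$ or the next member of the gallery, and let $A'\subset B'$ be any alcove. For $N\gg0$, a minimal gallery from $A$ to $A'+N\xi$ consists of forward steps and at most one crossing of a $\Phi_M$-wall $\Pi$. Both $\Pi$ and $x\Pi$ are $\Phi_M$-walls, so this crossing changes the length exactly as it does for $x_M$. Hence $A'+N\xi$ is accessible.

We thus reach an accessible alcove $A$ whose closure contains a rational point lying over the axis of $x_M$. Replace $\omega$ by $\omega_A$, and let $p\in\overline{\mathfrak a}$ be the corresponding point. Then $\zeta$ is the Newton vector of the new $x_M$. ∎

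## 5. Proof of Theorem 4.1

Fix $\omega$, $p$ and $\zeta$ as in Lemma 4.3.

First suppose that $\Phi_M=\Phi$. Then $x$ is constant near $\omega$. Only finitely many $\nu$ have $\delta(x,\nu)=d$, so all coordinates of $\omega$ are finite. By (3.1) there is only one pair near $\omega$, contradicting $\omega\in\mathcal B_d$. Hence $\Phi_M\ne\Phi$.

Choose a chamber $D$ with $\mathfrak f\subset\overline D$ such that $\zeta$ is dominant for $\Delta_M=\Delta_D\cap\Phi_M$. Write
$$\bar x^{-1}=m\,u\,\sigma_D^{-1},\qquad m\in W_M,\quad u\in W,\quad u\sigma_D^{-1}\Delta_M=\Delta_M .$$
The chamber $uD$ has $\bar x^{-1}\mathfrak f$ as a face, and it induces the same positive system on $\Phi_M$ as $D$ does. Therefore
$$\Psi:=\{\alpha:\ \alpha(\mathfrak f)>0>\alpha(\bar x^{-1}\mathfrak f)\}=\{\alpha:\ \alpha(D)>0>\alpha(uD)\}.$$
The first description shows that $\Psi$ is $W_M$-stable. The second shows that $\Psi$ has the same span as the support $\operatorname{supp}(u)\subset\Delta_D$.

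### Step 1. The support of $u$ meets every orbit $o$

Let $J_0$ be the union of the orbits meeting $\operatorname{supp}(u)$, and suppose that $J_0\ne\Delta_D$. Put $J_1=\Delta_M\setminus J_0$, and let $\alpha\in J_1$.

The simple root $u\sigma_D^{-1}\alpha\in\Delta_M$ is congruent to $\sigma_D^{-1}\alpha\notin J_0$ modulo the span of $J_0$. So these two simple roots are equal, and $J_1$ is $\sigma_D$-stable.

The span of $\Psi$ is $s_\alpha$-stable and does not contain $\alpha$, so it is orthogonal to $\alpha$. Hence $J_1\perp J_0$.

It follows that $J=J_0\cup J_1$ is a proper subset of $\Delta_D$. Otherwise, transitivity of $\sigma$ on the components would force $J_0=\emptyset$ and $\Phi_M=\Phi$.

Now $\bar x\in W_J\sigma_D$ and $\Phi_M\subset\Phi_J$, so Lemma 3.4 applies near $\omega$. Since $\omega$ is a limit of pairs with $\delta=d$, part 1 of that lemma shows that all pairs near $\omega$ satisfy the hypothesis of part 2. The resulting pairs $(x_J,\nu_J)$ converge as $(x,\nu)\to\omega$. By induction on the rank, $\delta$ is constant near $\omega$. This is a contradiction.

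### Step 2. Every coordinate $n_o$ of $\omega$ is $+\infty$

Let $\xi\in\mathfrak f\cap Q^\vee$. By Step 1, $\varpi_o^D-u\varpi_o^D$ is a nonempty sum of elements of $\Psi$. Hence
$$\langle\varpi_o^D,\xi-\bar x\xi\rangle=\langle\varpi_o^D-u\varpi_o^D,\xi\rangle>0 .$$
By (4.2), passing from $\omega$ to $\omega_{\mathfrak a+N\xi}$ lowers $n_o$ by $N$ times this number. All these points lie in $\mathcal B_d$, on which $n_o\ge0$. Therefore $n_o=+\infty$ at $\omega$.

### Step 3. The vector $\zeta$ is zero

Suppose that $\zeta\ne0$. We first find a root $\alpha_0\in\Psi$ with $\alpha_0(\zeta)>0$.

Both $\zeta$ and $u\sigma_D^{-1}\zeta=m^{-1}\zeta$ are $\Delta_M$-dominant, so they are equal. If $\Psi$ vanished on $\zeta$, then $u$ would fix $\zeta$, and hence so would $\sigma_D$. By Step 1, all of $\Delta_D$ would then vanish on $\zeta$. So some root of $\Psi$ is nonzero on $\zeta$.

Let $\rho_{\mathfrak f}$ be half the sum of the roots positive on $\mathfrak f$. Then
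$$\psi:=\sum_{\alpha\in\Psi}\alpha=\rho_{\mathfrak f}-\bar x^{-1}\rho_{\mathfrak f}.$$
Since $\bar x\zeta=\zeta$, we have $\psi(\zeta)=0$. This gives $\alpha_0$.

Let $\zeta'\in Q^\vee$ be a positive multiple of $\zeta$. Choose $\xi\in\mathfrak f\cap Q^\vee$ with $\alpha(\xi)\ge|\alpha(\zeta')|$ for all $\alpha\in\Psi$. Fix a pair $(x,\nu)$ with $\delta=d$, sufficiently near $\omega$. By (4.2),
$$\ell(x)-\ell(x_{\mathfrak a+\xi})=2\rho_{\mathfrak f}(\xi-\bar x\xi)=2\psi(\xi).$$

We have $x^{-1}p-p=-\bar x^{-1}\mu_x-\zeta$. So Lemma 3.2 gives the same group $R$ for $(\mathfrak a,p)$ and for $(\mathfrak a+\xi,p+\xi)$. Its set of roots is
$$(-\Psi)\cup\{\alpha\in\Phi_M:\alpha(\zeta)=0\}.$$
Over $\mathbb F_q((t))$, put
$$S=I\cap R,\qquad S'=I_{\mathfrak a+\xi}\cap R=t^{-\xi}St^{\xi}.$$
Then $S'$ is a subgroup of $S$ of index $q^{\psi(\xi)}$.

Give $R$ the left Haar measure with $\operatorname{vol}S=1$. Put $Y=\{r\in S:\nu_{\dot xr}=\nu\}$ and $Y'=Y\cap S'$. By Lemma 3.2,
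$$\operatorname{vol}Y=P_x(\nu),\qquad\operatorname{vol}Y'=q^{-\psi(\xi)}P_{x_{\mathfrak a+\xi}}(\nu).$$
By Lemma 4.2, these volumes are nonzero for large $q$, and
$$\operatorname{vol}(Y\setminus Y')=O(q^{-1})\operatorname{vol}Y'.\tag{5.1}$$

Let $\gamma$ be conjugation by $t^{\zeta'}$. It fixes $\dot x$, since $\bar x\zeta'=\zeta'$. It preserves the measure on $R$, since $\psi(\zeta')=0$. By the choice of $\xi$, it maps $S'$ into $S$. Hence $\gamma Y'\subset Y$, and for every $n\ge1$,
$$\operatorname{vol}(\gamma^nY'\setminus Y')\le\sum_{j=0}^{n-1}\operatorname{vol}(\gamma^{j+1}Y'\setminus\gamma^jY')\le n\operatorname{vol}(Y\setminus Y').\tag{5.2}$$

On the other hand, $Y'$ is right invariant under $U_{-\alpha_0+N}$ for some $N$ independent of $q$. So $\gamma^nY'$ is right invariant under $U=U_{-\alpha_0+N-n\alpha_0(\zeta')}$. Fix $n$, independent of $q$, so large that $U\cap S=1$.

Each coset $rU$ has $q$ elements, of which at most one lies in $S$. Therefore
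$$\operatorname{vol}(\gamma^nY'\setminus Y')\ge(1-q^{-1})\operatorname{vol}Y'.$$
As $q\to\infty$, this contradicts (5.1) and (5.2). Hence $\zeta=0$.

### Step 4. A conical family

We now have $xp-p\in\mathfrak f$ near $\omega$. Let $\eta_1,\dots,\eta_l\in P^\vee$ be the fundamental coweights of $D$ that span $\mathfrak f$. Fix one $x$ sufficiently near $\omega$. For $\mathbf k\in\mathbb N^l$, define $x_{\mathbf k}\in\mathcal W$ by
$$x_{\mathbf k}(v)=x(v)+\sum_jk_j\eta_j .$$
Then $\|x_{\mathbf k}(0)\|_o=\|x(0)\|_o+\sum_jk_j\|\eta_j\|_o$.

Every pair sufficiently near $\omega$ has the form $(x_{\mathbf k},\nu)$. As it tends to $\omega$, all coordinates of $\mathbf k$ tend to $+\infty$. By Step 2, so do all coordinates of $\mathbf n(x_{\mathbf k},\nu)$.

For $z\in\mathcal O^l$, let $\Lambda(z)$ act on the $\mu$-weight space of $V_o$ by
$$\prod_jz_j^{\,\|\eta_j\|_o-\langle\mu,\eta_j\rangle}.$$
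The exponents are nonnegative integers. Define $f_o:\mathcal O^l\times I\to\mathcal O$ by
$$f_o(z,i)=t^{\|x(0)\|_o}\operatorname{tr}\bigl(\Lambda(z)\dot xi\mid V_o\bigr).$$
For $\mathbf k,\mathbf n\ge0$, put
$$Z(\mathbf k,\mathbf n)=\{(z,i):\ \operatorname{val}z_j\ge k_j\text{ for all }j,\ \ \operatorname{val}f_o(z,i)\ge n_o\text{ for all }o\}.$$
This set is the preimage of a closed subvariety of a finite-dimensional truncation of $\mathcal O^l\times I$. We compute codimensions and irreducible components in a sufficiently large truncation.

Let $Z^\circ(\mathbf k,\mathbf n)$ be the open part where $\operatorname{val}z_j=k_j$ for all $j$. Put
$$E(\mathbf k,\mathbf n)=|\mathbf k|+|\mathbf n|-\operatorname{codim}Z(\mathbf k,\mathbf n),$$
and define $E^\circ$ in the same way from $Z^\circ$. Both take values in $\mathbb Z\cup\{-\infty\}$. Writing $\mathbf e_j$ for the unit vectors, we have
$$E(\mathbf k,\mathbf n)=\max\Bigl(E^\circ(\mathbf k,\mathbf n),\ \max_jE(\mathbf k+\mathbf e_j,\mathbf n)-1\Bigr).\tag{5.3}$$

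**(a) The meaning of $E^\circ$.** Fix $z$ with $\operatorname{val}z_j=k_j$ for all $j$. Units of $\mathcal O$ have $e$-th roots. So there is $h\in T(\mathcal O)$, depending only on $z$, such that each $f_o(z,i)$ is a unit multiple of
$$t^{\|x_{\mathbf k}(0)\|_o}\chi_o(\dot x_{\mathbf k}hi).$$
Let $\nu$ be any dominant $\sigma$-invariant vector with $\mathbf n=\mathbf n(x_{\mathbf k},\nu)\ge0$. Applying Lemma 3.1 to the fibre over each $z$ gives
$$E^\circ(\mathbf k,\mathbf n)=\max_{\nu'\le\nu}\Bigl(\theta(x_{\mathbf k},\nu')-|\mathbf n(x_{\mathbf k},\nu')-\mathbf n|\Bigr).\tag{5.4}$$
The maximum is over pairs $(x_{\mathbf k},\nu')$, and $\mathbf n(x_{\mathbf k},\nu')\ge\mathbf n$ for each of them.

**(b) For large $\mathbf n$, the function $E$ is nondecreasing in every variable.** Choose a positive multiple $N$ of $e$ such that $Np\in Q^\vee$ and
$$N(xp-p)=\sum_jc_j\eta_j\qquad\text{with }c_j\in e\mathbb Z .$$
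All $c_j$ are positive, because $xp-p\in\mathfrak f$.

For $a\in k^\times$, let $\phi_a$ be the substitution $t^{1/e}\mapsto a^{N/e}t^{1/e}$. Let $\tau_a$ be $\phi_a$ followed by conjugation by $(Np)(a)$. Then $\tau_a$ acts on $U_{\tilde\alpha}$ with weight $N\tilde\alpha(p)$, and
$$\tau_a(\dot x)=\Bigl(\sum_jc_j\eta_j\Bigr)(a)^{-1}\,\dot x .$$
Let $\mathbb G_m$ act on $\mathcal O^l\times I$ by
$$a\cdot(z,i)=\bigl((a^{c_j}\phi_a(z_j))_j,\ \tau_a(i)\bigr).$$
Since $p\in\overline{\mathfrak a}$, all the weights are nonnegative. So every point has a limit as $a\to0$.

Conjugation invariance of the trace gives
$$f_o(a\cdot(z,i))=a^{r_o}\phi_a\bigl(f_o(z,i)\bigr),\qquad r_o=\sum_jc_j\|\eta_j\|_o-N\|x(0)\|_o .$$
Thus $Z(\mathbf k,\mathbf n)$ is $\mathbb G_m$-stable, and so is each of its irreducible components.

Suppose that $r_o+Nn_o>0$ for all $o$. Increasing one $k_j$ or one $n_o$ by $1$ imposes a single equation $\varphi=0$. Here $\varphi$ is the coefficient of $t^{k_j}$ in $z_j$, or of $t^{n_o}$ in $f_o$. In both cases $\varphi$ has positive weight, so it vanishes at every limit point as $a\to0$.

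Each irreducible component of $Z(\mathbf k,\mathbf n)$ is closed and stable, so it contains such a limit point. Hence it meets $\{\varphi=0\}$. By Krull's principal ideal theorem, the codimension increases by at most one. This proves (b).

**(c) The function $E$ is eventually constant.** Let $\theta_{\max}$ be an upper bound for $\theta$. Take a pair $(x_{\mathbf k},\nu)$ near $\omega$, and put $\mathbf n=\mathbf n(x_{\mathbf k},\nu)$. For every $\mathbf k'\ge\mathbf k$,
$$\mathbf n=\mathbf n\Bigl(x_{\mathbf k'},\ \nu+\sum_j(k_j'-k_j)\eta_j^\diamond\Bigr).$$
So (5.4) gives $E^\circ(\mathbf k',\mathbf n)\le\theta_{\max}$.

Iterate (5.3), and use the trivial bound $E(\mathbf k',\mathbf n)\le|\mathbf n|$ for the remaining terms. This gives $E(\mathbf k,\mathbf n)\le\theta_{\max}$.

These indices $(\mathbf k,\mathbf n)$ become arbitrarily large in all coordinates at once. By (b), $E$ is therefore bounded above on the whole region where it is monotone. Hence $E$ equals a constant $E_\infty$ once all coordinates of $\mathbf k$ and $\mathbf n$ are large. By (5.3), $E^\circ=E_\infty$ there as well.

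**(d) Conclusion.** Let $(x_{\mathbf k},\nu)$ be sufficiently near $\omega$, and put $\mathbf n=\mathbf n(x_{\mathbf k},\nu)$. For each pair $(x_{\mathbf k},\nu')$ with $\nu'\le\nu$, formula (5.4) applied to $\nu'$ gives
$$\theta(x_{\mathbf k},\nu')\le E^\circ\bigl(\mathbf k,\mathbf n(x_{\mathbf k},\nu')\bigr)=E_\infty .$$
In particular $E_\infty$ is finite, since pairs with $\delta=d$ occur arbitrarily near $\omega$.

If $\nu'\ne\nu$, then $|\mathbf n(x_{\mathbf k},\nu')-\mathbf n|\ge1$ by (3.1). So the maximum $E_\infty$ in (5.4) can only be attained at $\nu'=\nu$. Therefore
$$\theta(x_{\mathbf k},\nu)=E_\infty .$$
Thus $\theta$ is constant near $\omega$. By (4.1), so is $\delta$. This contradicts $\omega\in\mathcal B_d$ and proves Theorem 4.1. ∎

## 6. Computing the table

A *candidate* consists of an integer $C$ and a table, with values in the finite set (3.4), indexed by the truncated data of Theorem A with all $n_o\ge0$. It defines a function $\delta^*$ on pairs, where we put $\delta^*=-\infty$ if some $n_o<0$.

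By (F1), we have $\delta^*=\delta$ if and only if $\delta^*$ satisfies (3.3) and takes the values prescribed by Lemma 3.3(1) on axial elements.

Represent a pair as $(x,\nu_y)$ with $y\in W_ax$. There are finitely many choices of $\bar x$ and $\bar y$. For each choice, the following are explicitly definable in Presburger arithmetic in terms of $x(0)$ and $y(0)$:

* the lengths and the decomposition $w_1t^\lambda w_2$;
* the integers $n_o$ and the condition $\nu_x=\nu_y$;
* axiality, after eliminating $p$ from the rational linear system $p\in\overline{\mathfrak a}$, $\ \bar x(xp-p)=xp-p$.

So the correctness of a candidate is a sentence of Presburger arithmetic, and is decidable. Test the candidates one after another. By Theorem 4.1 some candidate is correct, so the procedure terminates. Formula (3.2) converts its output into the table of Theorem A. This completes the proof. ∎
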